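\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newenvironment{proof}[1]{\begin{trivlist}\item[]{\em Proof of #1:}}{\hfill$\Box$\end{trivlist}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\title{A critical angle for the convexity of level sets,\\ and the problems of Lions and Brezis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a convex domain, the solution of $\Delta u+\la u=-1$ with zero boundary values has convex level sets at $\la=0$, and so does its normalised limit as $\la$ increases to the first eigenvalue $\la_1$. We show that convexity can be lost in between, so that a conjecture of Lions fails even for a linear equation with constant coefficients. On a convex polygon, the level sets are convex for $\la$ close to $\la_1$ if and only if every angle is at least $20^\circ$. We then answer a question of Brezis for every positive, nondecreasing, convex nonlinearity $f$: the minimal solutions of $-\Delta u=\la f(u)$ have convex level sets on all convex domains if and only if $f$ is constant. We also obtain counterexamples with concave nonlinearities, including $(1+u)^p$ for $7/9<p<1$ and one of Fisher--KPP type.
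\end{abstract}

\section{Introduction}

Let $\Om$ be a bounded convex planar domain, with first Dirichlet eigenvalue $\la_1$ and positive eigenfunction $\phi$. For $0\le\la<\la_1$, let $u_\la$ be the solution of
\begin{align}\label{eq:lin}
\left\{\begin{array}{rll}
-\Delta u_\la&=1+\la u_\la&\text{in }\Om\\
u_\la&=0&\text{on }\pa\Om.
\end{array}\right.
\end{align}
This positive function is the amplitude of a membrane driven by a uniform periodic load below its fundamental frequency. Also, $1+\la u_\la$ is the expectation of $e^{\la\tau}$, where $\tau$ is the exit time from $\Om$ of Brownian motion with generator $\Delta$. A function $w$ is called \emph{quasiconcave} if all of the sets $\{w>t\}$ are convex. The torsion function $u_0$ is quasiconcave, by Makar-Limanov \cite{ML} in the plane and Kennington \cite{Ke} in all dimensions. At the other end of the range, $(\la_1-\la)u_\la$ converges to a multiple of $\phi$, which is log-concave by Brascamp and Lieb \cite{BL}. Our first aim is to decide whether $u_\la$ is quasiconcave between these two ends.

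Up to a constant factor, \eqref{eq:lin} is the case $f(s)=1+s$ of the problem
\begin{align}\label{eq:semi}
-\Delta u=\la f(u)\ \text{ in }\Om,\qquad u>0\ \text{ in }\Om,\qquad u=0\ \text{ on }\pa\Om .
\end{align}
Lions \cite[Remark 3]{Li} conjectured that solutions of \eqref{eq:semi} on convex domains are quasiconcave for general $f$. Brezis \cite[Open Problem 3]{Br} raised the question for minimal solutions. Hamel, Nadirashvili and Sire \cite{HNS} disproved the general conjecture using specially chosen nonlinearities. Recently Zhang \cite{Zh} found minimal, strictly stable solutions which are not quasiconcave, for certain superlinear $f$; see also the survey \cite{Zh2}. These works do not determine for which $f$ quasiconcavity holds. In particular, the construction in \cite{Zh} takes place near a turning point of the one-dimensional problem, and there is no turning point when $f$ is affine or concave. As far as we know, no counterexample was available in those cases. Our second aim is to treat them, and to give a complete answer for convex $f$.

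\subsection{An approximation for solutions near a vertex}

In our examples for \eqref{eq:lin}, convexity is lost near a sharp vertex. Given $0<\alpha<\pi$, we use polar coordinates and write
\begin{align*}
\Sigma=\{r>0,\ |\theta|<\alpha/2\},\qquad \Sigma_R=\Sigma\cap\{r<R\},\qquad m=\pi/\alpha .
\end{align*}
The rays $\theta=\pm\alpha/2$ are the \emph{sides} of $\Sigma$. We set
\begin{align*}
H=r^m\cos m\theta,\qquad\text{and, if }\alpha<\tfrac\pi2,\qquad Q=\frac{r^2}{4}\left(\frac{\cos2\theta}{\cos\alpha}-1\right).
\end{align*}
Both functions are positive in $\Sigma$ and vanish on its sides, and $\Delta H=0$, $\Delta Q=-1$. In Cartesian coordinates, $Q$ is a multiple of $x^2\tan^2(\alpha/2)-y^2$, the parabolic profile of a strip whose width is that of $\Sigma$ at $x$.

\begin{thm}\label{thm:approx}
Let $0<\alpha<\pi/2$ and $L,R_0,\eps>0$. There is $\rho\in(0,R_0)$, depending only on these numbers, with the following property. Suppose that $u\ge0$ is continuous on $\overline{\Sigma_{R_0}}$, vanishes on the sides, and satisfies
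\begin{align}\label{eq:V}
-\Delta u=1+Vu\ \text{ in }\Sigma_{R_0},\qquad\text{for some measurable }V\text{ with }0\le V\le L .
\end{align}
Then there is a number $\Lambda\ge0$ such that
\begin{align*}
|u-(Q+\Lambda H)|\le\eps\,(Q+\Lambda H)\qquad\text{in }\Sigma_\rho .
\end{align*}
\end{thm}

Corner expansions containing $Q$ and $H$ are classical (see \cite{Ko}, \cite{MD}), and for a single solution the term $\Lambda H$ is negligible as $r\to0$. What we need is that $\rho$ does not depend on the size of $u$. For a large solution, the whole transition from $Q$ to $\Lambda H$ then occurs inside $\Sigma_\rho$. Each of $Q$ and $H$ is quasiconcave, but their sum need not be.

\begin{prop}\label{prop:model}
Let $0<\alpha<\pi/2$. The function $Q+H$ is quasiconcave in $\Sigma$ if and only if $\alpha\ge\pi/9$.
\end{prop}

The value $\pi/9$ can be seen from the low level curves. After rescaling, the normal derivative on a side is $r+r^{m-1}$, so these curves lie at a distance from the side roughly proportional to $(r+r^{m-1})^{-1}$. This function of $r$ is convex exactly when $m\le9$. Theorem \ref{thm:approx} and Proposition \ref{prop:model} are proved in Section \ref{sec:approx}.

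\subsection{The critical angle for the linear equation}

For polygons and for $\la$ near $\la_1$, this is the only obstruction to quasiconcavity.

\begin{thm}\label{thm:angle}
Let $\Om$ be a convex polygon. There exists $\la_0<\la_1$ such that the following holds for all $\la\in(\la_0,\la_1)$.
\begin{enumerate}
\item[(i)] If $\Om$ has an angle smaller than $\pi/9$, then $u_\la$ is not quasiconcave.
\item[(ii)] If every angle of $\Om$ is at least $\pi/9$, then $u_\la$ is quasiconcave.
\end{enumerate}
\end{thm}

The proof is in Section \ref{sec:angle}. At the angle $\pi/9$ itself the model $Q+H$ is degenerate, and the outcome is decided by the next terms in the expansion of $u_\la$.

\subsection{Convex and concave nonlinearities}

Let $f:[0,\infty)\to(0,\infty)$ be nondecreasing and locally Lipschitz, and let $G_\Om$ be the Dirichlet Green operator of $-\Delta$. If \eqref{eq:semi} has a bounded nonnegative supersolution, then the iterates
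\begin{align}\label{eq:iter}
u^{(0)}=0,\qquad u^{(i+1)}=\la\,G_\Om f(u^{(i)})
\end{align}
increase to a solution which lies below every nonnegative supersolution. This is the \emph{minimal solution}. We write $\la^*(\Om)\in(0,\infty]$ for the supremum of the values of $\la$ for which it exists.

\begin{thm}\label{thm:semi}
Let $f:[0,\infty)\to(0,\infty)$ be nondecreasing, locally Lipschitz, and either convex or concave. Suppose that
\begin{align*}
\liminf_{s\to\infty}s^{-p}f(s)>0\qquad\text{for some }p>\tfrac79 .
\end{align*}
Then there are an isosceles triangle $\Om$ and $\la\in(0,\la^*(\Om))$ for which the minimal solution of \eqref{eq:semi} is not quasiconcave. For each $n\ge2$, the same conclusion holds for some smooth, bounded, uniformly convex domain in $\R^n$.
\end{thm}

A nonconstant, nondecreasing, convex function grows at least linearly. Together with the quasiconcavity of the torsion function, this gives a classification.

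\begin{cor}\label{cor:convex}
Let $n\ge2$, and let $f:[0,\infty)\to(0,\infty)$ be nondecreasing and convex. The minimal solution of \eqref{eq:semi} is quasiconcave for every smooth, bounded, convex $\Om\subset\R^n$ and every $\la\in(0,\la^*(\Om))$ if and only if $f$ is constant.
\end{cor}

By perturbing the linear equation we can also allow $f(0)=0$.

\begin{cor}\label{cor:kpp}
For each $n\ge2$ there are a smooth, bounded, uniformly convex domain $\Om\subset\R^n$ and a real analytic, strictly concave $f$ with $f(0)=f(1)=0$, such that \eqref{eq:semi} with $\la=1$ has exactly one solution, and this solution is not quasiconcave.
\end{cor}

\begin{rem}
Some growth condition is needed in Theorem \ref{thm:semi}. By \cite[Theorem 3.3]{Ke}, $u^{2/5}$ is concave on smooth convex domains whenever $s^{-3/5}f(s)$ is strictly decreasing and $t^{1/2}f(t^{5/2})$ is concave. For $f(s)=(1+s)^p$ these conditions hold when $0\le p\le4/29$, while Theorem \ref{thm:semi} applies when $p>7/9$. We do not know what happens for the exponents in between.
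\end{rem}

\section{Minimal solutions of semilinear equations}\label{sec:semi}

In this section we assume Theorem \ref{thm:approx} and Proposition \ref{prop:model}, and deduce Theorem \ref{thm:semi} and Corollary \ref{cor:kpp}. A function $w$ on a convex set fails to be quasiconcave exactly when there are points $P_0,P_2$, and $P_1$ on the segment between them, with
\begin{align}\label{eq:triple}
w(P_1)<\min\{w(P_0),w(P_2)\}.
\end{align}
In particular, if $w_j\to w$ pointwise and $w$ is not quasiconcave, then neither is $w_j$ for large $j$.

\begin{lem}\label{lem:large}
Let $\alpha<\pi/9$, and let $u_j$ satisfy the hypotheses of Theorem \ref{thm:approx} with $L$ and $R_0$ independent of $j$. If $u_j\to\infty$ pointwise in $\Sigma_{R_0}$, then $u_j$ is not quasiconcave for large $j$.
\end{lem}
\begin{proof}{Lemma \ref{lem:large}}
By Proposition \ref{prop:model}, $U=Q+H$ satisfies \eqref{eq:triple} at some $P_0,P_1,P_2\in\Sigma$. Choose $\eps>0$ so that
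\begin{align*}
(1+\eps)U(P_1)<(1-\eps)\min\{U(P_0),U(P_2)\},
\end{align*}
and let $\rho$ and $\Lambda_j$ be given by Theorem \ref{thm:approx}. Evaluating at any one point of $\Sigma_\rho$ shows that $\Lambda_j\to\infty$. Hence $\ell_j=\Lambda_j^{-1/(m-2)}\to0$, and the points $\ell_jP_i$ lie in $\Sigma_\rho$ for large $j$. Since $(Q+\Lambda_jH)(\ell_jP)=\ell_j^2U(P)$, the function $u_j$ satisfies \eqref{eq:triple} at these points.
\end{proof}

For $f$ as in Theorem \ref{thm:semi}, the limit $a=\lim_{s\to\infty}f(s)/s\in[0,\infty]$ exists. If $f$ is concave, then $a<\infty$ and $f(s)\ge as$. If $f$ is convex, then $a>0$. So one of the following holds:
\begin{enumerate}
\item[(A)] $f$ is concave and $a=0$;
\item[(B)] $0<a<\infty$, and $f(s)\ge as$ for all $s$;
\item[(C)] $f$ is convex, and either $a=\infty$, or $a<\infty$ and $f(s)<as$ for some $s$.
\end{enumerate}
In cases (A) and (B), $f$ has a global Lipschitz constant $L_f$, and we use Lemma \ref{lem:large}.

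\begin{prop}\label{prop:A}
In case \emph{(A)}, where necessarily $p<1$, let $\Om$ be a convex polygon with an angle $\pi/m$, where $9<m<2/(1-p)$. Then $\la^*=\infty$, and the minimal solution is not quasiconcave for all large $\la$.
\end{prop}
Such an $m$ exists because $p>7/9$. The number $1-2/m$ is the critical exponent for sublinear equations in cones found in \cite{KLMS}.
\begin{proof}{Proposition \ref{prop:A}}
Since $a=0$, a large multiple of $G_\Om1$ is a supersolution for any given $\la$. Let $u$ be the minimal solution. Fix a closed disc $B\subset\Om$, and set $\mu=\min_Bu>0$. We have $f(s)\ge cs^p$ for all $s\ge0$, and so $u\ge c\la\mu^p\,G_\Om1_B$. Taking the minimum over $B$ gives $\mu\ge c\la^{1/(1-p)}$, and therefore $u\ge c\la^{1/(1-p)}G_\Om1_B$. Here $c>0$ changes from line to line but is independent of $\la$.

Place the vertex at the origin, so that $\Om$ agrees with $\Sigma$ near $0$. By Hopf's lemma, $G_\Om1_B\ge cH$ on a small arc $r=R$. By the maximum principle the same holds in $\Sigma_R$. For large $\la$, the function $\hat u(P)=u(P/\sqrt\la)/f(0)$ satisfies \eqref{eq:V} in $\Sigma_1$, with $V=(f(u)-f(0))/u\in[0,L_f]$. Moreover,
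\begin{align*}
\hat u\ge c\,\la^{\frac1{1-p}-\frac m2}H ,
\end{align*}
which tends to infinity with $\la$. Lemma \ref{lem:large} now applies.
\end{proof}

\begin{prop}\label{prop:B}
In case \emph{(B)}, let $\Om$ be a convex polygon with an angle smaller than $\pi/9$. The minimal solution exists for $0<\la<\la_1/a$, and is not quasiconcave when $\la$ is close to $\la_1/a$.
\end{prop}
\begin{proof}{Proposition \ref{prop:B}}
Given $\la<\la_1/a$, choose $b>a$ with $\la b<\la_1$. Then $f(s)\le bs+C$ for some $C>0$, and the solution of $-\Delta w=\la(bw+C)$ with zero boundary values is a supersolution.

Let $\mu_j\uparrow\la_1/a$, and let $u_j$ be the minimal solution for $\la=\mu_j$. With $g(s)=f(s)-as\ge0$, testing against $\phi$ gives
\begin{align}\label{eq:test}
(\la_1-a\mu_j)\int_\Om u_j\phi=\mu_j\int_\Om g(u_j)\phi .
\end{align}
Suppose that a subsequence is bounded in $L^2$. It is then bounded in $H^1_0$, and a further subsequence converges in $L^2$ to some nonnegative $u_\infty\in H_0^1(\Om)$. By \eqref{eq:test}, $g(u_\infty)=0$ almost everywhere. As $g(0)>0$, the function $u_\infty$ is bounded below by a positive constant, which is impossible in $H^1_0(\Om)$. Hence $\|u_j\|_{L^2}\to\infty$.

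The functions $u_j/\|u_j\|_{L^2}$ have Laplacians bounded in $L^2$. So every subsequence has a further subsequence converging in $L^2$ and locally uniformly. The limit is nonzero, nonnegative and superharmonic, and hence positive. Thus $u_j\to\infty$ pointwise. Finally, $u_j/(\mu_jf(0))$ satisfies \eqref{eq:V} near the vertex with $L=\la_1L_f/a$, and we apply Lemma \ref{lem:large}.
\end{proof}

In case (C) the one-dimensional problem has a turning point. We follow the idea of Zhang \cite{Zh}, which has a precursor in Wang's example \cite{Wa} for the mean curvature equation, and let the width of the domain vary slowly near its critical value. The argument below needs no nondegeneracy of the turning point and no further smoothness of $f$.

\begin{prop}\label{prop:C}
In case \emph{(C)}, there is an isosceles triangle with $\la^*>1$ on which the minimal solution for $\la=1$ is not quasiconcave.
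\end{prop}
\begin{proof}{Proposition \ref{prop:C}}
\emph{Step 1: the turning point.} For $M>0$, let $Z_M(y)$ solve $-Z''=f(Z)$, $Z(0)=M$, $Z'(0)=0$, and let $\mathsf h(M)$ be its first positive zero. With $F(s)=\int_0^sf$,
\begin{align*}
\mathsf h(M)=\int_0^M\frac{ds}{\sqrt{2F(M)-2F(s)}}=\sqrt{2F(M)}\int_0^{\pi/2}\frac{\sin\varphi\,d\varphi}{f\big(F^{-1}(F(M)\sin^2\varphi)\big)} .
\end{align*}
Thus $\mathsf h(0+)=0$. Since $f$ is locally Lipschitz and differentiable off a countable set, $\mathsf h$ is differentiable by dominated convergence.

Write $h=\mathsf h(M)$, and let $\langle\cdot\rangle$ be the average over $(-h,h)$ with weight $\cos(\pi y/2h)$. The equation gives
\begin{align*}
\Big(\frac{\pi}{2h}\Big)^2=\frac{\langle f(Z_M)\rangle}{\langle Z_M\rangle},
\end{align*}
and $Z_M(y)\ge M(1-|y|/h)$ by concavity. For each $b<a$ we have $f(s)\ge bs-C_b$. It follows that $\limsup_{M\to\infty}\mathsf h(M)\le\pi/(2\sqrt a)$, where the right hand side is $0$ if $a=\infty$. If $a<\infty$, then $f(s)-as$ is nonincreasing and eventually negative. So for large $M$ we have $\langle f(Z_M)-aZ_M\rangle<0$, that is, $\mathsf h(M)>\pi/(2\sqrt a)$. In both cases $\mathsf h$ attains its maximum $h^*$. Let $M^*$ be the smallest maximiser, so that $\mathsf h'(M^*)=0$.

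\emph{Step 2: the level sets of the profiles.} For $0<h\le h^*$, the minimal solution on $(-h,h)$ is $Z_{M(h)}$, where $M(h)$ is the least $M$ with $\mathsf h(M)=h$. The function $M(h)$ is increasing, and tends to $M^*$ as $h\uparrow h^*$. Fix $h_0\in(0,h^*)$ and $0<t<M(h_0)$. For $h_0\le h\le h^*$, the profile $Z_{M(h)}$ takes the value $t$ at $y=\pm Y(h)$, where
\begin{align*}
Y(h)=h-D(M(h)),\qquad D(M)=\int_0^t\frac{ds}{\sqrt{2F(M)-2F(s)}} .
\end{align*}
Since $D'(M^*)<0$ and $h^*-h=o(M^*-M(h))$, we have
\begin{align*}
\frac{Y(h^*)-Y(h)}{h^*-h}\to+\infty\qquad\text{as }h\uparrow h^* .
\end{align*}
So for some $h_1\in(h_0,h^*)$, the point $(h_1,Y(h_1))$ lies strictly below the chord of $Y$ over $[h_0,h^*]$. As $Y$ is continuous at $h^*$, the same is true of the chord over $[h_0,h_2]$ for some $h_2\in(h_1,h^*)$. Lowering this chord slightly, we obtain collinear points $(h_j,y_j)$, $j=0,1,2$, with $0<y_j<h_j$ and
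\begin{align}\label{eq:1d}
Z_{M(h_1)}(y_1)<t<\min\{Z_{M(h_0)}(y_0),\,Z_{M(h_2)}(y_2)\}.
\end{align}

\emph{Step 3: long triangles.} Fix $h_3\in(h_2,h^*)$, and for small $\delta>0$ let
\begin{align*}
\Om_\delta=\{(x,y):|y|<\delta x<h_3\}.
\end{align*}
Set $\bar u=Z_{M^*}(h^*y/h_3)$ and $\kappa=(h_3/h^*)^2<1$. Then $-\Delta\bar u=\kappa^{-1}f(\bar u)$, so $\la^*(\Om_\delta)>1$. Let $u$ be the minimal solution for $\la=1$. The operator $\cS w=G_{\Om_\delta}f(w)$ is monotone and convex, and $u=\cS u\le\cS\bar u\le\kappa\bar u$.

Suppose that $w\ge0$ and $u-w\le\sigma(\bar u-u)$ for some $\sigma>0$. Then $u\le(w+\sigma\bar u)/(1+\sigma)$, and applying $\cS$ gives
\begin{align*}
u-\cS w\le\sigma(\kappa\bar u-u)\le\kappa\sigma(\bar u-u).
\end{align*}
Starting from $w=0$ and $\sigma=\kappa/(1-\kappa)$, we find that the iterates \eqref{eq:iter} satisfy
\begin{align}\label{eq:geom}
0\le u-u^{(i)}\le\frac{\kappa^{i+1}}{1-\kappa}M^* ,
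\end{align}
uniformly in $\delta$. By the maximum principle we also have
\begin{align}\label{eq:barrier}
0\le u^{(i)}\le f(M^*)\,\frac{\delta^2x^2-y^2}{2(1-\delta^2)} .
\end{align}

Fix $h\in(0,h_3)$, and let $Z^{(i)}$ be the iterates \eqref{eq:iter} for the interval $(-h,h)$. We claim that $u^{(i)}(x+h/\delta,y)\to Z^{(i)}(y)$ as $\delta\to0$, locally uniformly in the strip $|y|<h$. This is clear for $i=0$. If it holds for $i$, then interior estimates give subsequential limits of $u^{(i+1)}(x+h/\delta,y)$. Each of them is a bounded solution of $-\Delta w=f(Z^{(i)})$ in the strip, and vanishes on the boundary by \eqref{eq:barrier}. The only such solution is $Z^{(i+1)}$, and the claim follows.

By \eqref{eq:geom}, we conclude that $u(h/\delta,y)\to Z_{M(h)}(y)$. The three points $(h_j/\delta,y_j)$ are collinear, so \eqref{eq:1d} gives \eqref{eq:triple} for small $\delta$.
\end{proof}

\begin{proof}{Theorem \ref{thm:semi}}
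The three propositions provide the triangle $\Om$, the value $\la<\la^*(\Om)$, and the minimal solution $u$. Let $D_j$ be an increasing sequence of smooth, bounded, uniformly convex domains with union $\Om\times\R^{n-2}$. Solutions on $\Om$ are supersolutions on $D_j$, so $\la^*(D_j)\ge\la^*(\Om)$. The Green functions of $D_j$ increase to that of $\Om\times\R^{n-2}$, whose integral over the last $n-2$ variables is the Green function of $\Om$. By induction and monotone convergence, each iterate \eqref{eq:iter} on $D_j$ increases with $j$ to the corresponding iterate on $\Om$. Exchanging the suprema in $i$ and $j$, the minimal solutions on $D_j$ converge pointwise to $u$. So they are not quasiconcave for large $j$.
\end{proof}

\begin{proof}{Corollary \ref{cor:kpp}}
Theorem \ref{thm:semi} with $f(s)=1+s$ gives a smooth, uniformly convex $\Om\subset\R^n$ and a positive solution $u$ of \eqref{eq:lin} which is not quasiconcave. Testing against $\phi$ shows that $\la<\la_1$. Let
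\begin{align*}
f_j(s)=1+\la s-e^{-js}-s^2/j .
\end{align*}
This function is strictly concave, vanishes at $0$, and increases with $j$. The quotient $f_j(s)/s$ decreases strictly from $\la+j$ to $-\infty$. When $\la+j>\la_1$, the theorem of Brezis and Oswald \cite{BO} therefore gives exactly one positive solution $w_j$ of $-\Delta w=f_j(w)$ with zero boundary values.

Since $f_j(s)\le1+\la s$, we have $w_j\le u$. For the equation with $f_{j+1}$, the function $w_j$ is a subsolution and $u$ is a supersolution, so $w_j\le w_{j+1}$ by uniqueness. The limit of the $w_j$ is positive, and solves \eqref{eq:lin} by dominated convergence. It is thus equal to $u$, and $w_j$ is not quasiconcave for large $j$. Dividing $w_j$ by the positive zero of $f_j$ gives the stated normalisation.
\end{proof}

\section{The approximation of solutions by $Q+\Lambda H$}\label{sec:approx}

We begin with a decomposition which is valid for every angle $\alpha<\pi$.

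\begin{lem}\label{lem:split}
Let $m>1$ and $LR^2\le1$. Let $u\ge0$ be continuous on $\overline{\Sigma_R}$, vanish on the sides, and satisfy \eqref{eq:V} in $\Sigma_R$. Write $u=v+w$, where
\begin{align*}
-\Delta v=1+Vv\ \text{ in }\Sigma_R,\qquad v=0\ \text{ on }\pa\Sigma_R .
\end{align*}
Then $0\le v\le R^2/3$. Moreover, there are $\Lambda\ge0$ and an absolute constant $C$ such that
\begin{align*}
|w-\Lambda H|\le C\big(LR^2+(r/R)^m\big)\Lambda H\qquad\text{in }\Sigma_{R/2}.
\end{align*}
\end{lem}
\begin{proof}{Lemma \ref{lem:split}}
The first eigenvalue of $\Sigma_R$ exceeds that of the disc of radius $R$, and so exceeds $L$. Hence $v$ exists, and the maximum principle holds in $\Sigma_R$ for $\Delta+V$ and $\Delta+L$. Comparison with $0$ and with $(R^2-r^2)/3$ gives the bounds on $v$. Also, $-\Delta w=Vw$ and $w\ge0$.

For $0\le\mu\le L$, let $w_\mu$ solve $\Delta w_\mu+\mu w_\mu=0$ in $\Sigma_R$ with the boundary values of $u$. Then $w_0\le w\le w_L$. Put $\chi=m\theta+\pi/2\in(0,\pi)$, and let $b_j$ be the coefficients of $u|_{r=R}$ in the basis $\sin j\chi$. Separating variables,
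\begin{align}\label{eq:series}
w_\mu=\sum_{j\ge1}b_j\Big(\frac rR\Big)^{jm}\frac{E_{jm}(\mu r^2)}{E_{jm}(\mu R^2)}\sin j\chi,\qquad
E_\nu(t)=\sum_{i\ge0}\frac{(-t/4)^i}{i!\,(\nu+1)\cdots(\nu+i)} .
\end{align}
For $\nu\ge1$ and $0\le t\le1$, the alternating series gives $1-t/8\le E_\nu(t)\le1$. Since $u\ge0$ and $|\sin j\chi|\le j\sin\chi$, we have $|b_j|\le jb_1$, and so
\begin{align}\label{eq:coef}
|b_j\sin j\chi|\le j^2b_1\cos m\theta .
\end{align}
Set $\Lambda=b_1R^{-m}$. The first term of \eqref{eq:series} is $(1+O(LR^2))\Lambda H$. By \eqref{eq:coef}, the sum of the others is $O((r/R)^m)\Lambda H$ for $r\le R/2$. Taking $\mu=0$ and $\mu=L$ proves the lemma.
\end{proof}

\begin{proof}{Theorem \ref{thm:approx}}
Since $\alpha<\pi/2$, there is $C_\alpha\ge1$ with
\begin{align*}
C_\alpha^{-1}r^2\cos m\theta\le Q\le C_\alpha r^2\cos m\theta .
\end{align*}
Take $R\le R_0$ such that $\delta=2C_\alpha LR^2\le1$, and write $u=v+w$ as in Lemma \ref{lem:split}. In $\Sigma_R$ we have $L(1+\delta)Q\le\delta$, so $(1+\delta)Q$ is a supersolution of the equation for $v$. On the other hand, $v-Q+C_\alpha R^{2-m}H$ is superharmonic, and nonnegative on $\pa\Sigma_R$. Therefore
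\begin{align*}
\big(1-C_\alpha^2(r/R)^{m-2}\big)Q\le v\le(1+\delta)Q .
\end{align*}
We combine this with the estimate on $w$. As $m>2$, the theorem follows by choosing first $R$, and then $\rho/R$, small.
\end{proof}

We turn to the level sets of $Q+\Lambda H$. If a $C^2$ function $w$ satisfies \eqref{eq:triple}, then its restriction to the segment has an interior minimum. So $w$ is quasiconcave on an open convex set if, at each point and for each unit vector $e$,
\begin{align}\label{eq:crit}
\pa_ew=0\quad\Longrightarrow\quad\pa_e^2w<0 .
\end{align}
Define the rotation invariant expression
\begin{align*}
\cK[w]=-\big(w_y^2w_{xx}-2w_xw_yw_{xy}+w_x^2w_{yy}\big).
\end{align*}
Condition \eqref{eq:crit} holds wherever $\cK[w]>0$. If $\cK[w]<0$ at an interior point, then $w$ has a strict local minimum there along the tangent line to the level curve, and is not quasiconcave.

Suppose that $w\in C^3$ vanishes on a straight line. Take coordinates in which the line is $y=0$, and set $\omega(x)=w_y(x,0)$. Then
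\begin{align}\label{eq:side}
\cK[w]=\omega\,(2\omega'^2-\omega\omega'')\,y+o(y).
\end{align}
In particular, $\cK[w]$ vanishes on the line. Let $X$ be the Banach space of $C^3$ functions on $\overline\Sigma\cap\{\frac34\le r\le\frac32\}$ which vanish on the sides. For $w\in X$, set
\begin{align*}
\cR[w](\theta)=\frac{\cK[w]|_{r=1}}{\cos m\theta}.
\end{align*}
The numerator is $C^1$ and vanishes at $\theta=\pm\alpha/2$. Hence $\cR$ is a continuous, homogeneous cubic polynomial map from $X$ to $C([-\alpha/2,\alpha/2])$. A direct calculation gives
\begin{align}\label{eq:RH}
\cR[H]=m^3(m-1)>0\qquad\text{for every }m>1 .
\end{align}

For the rest of this section, $m>2$. We use the notation
\begin{align*}
k=m-1,\qquad T=\tan\alpha,\qquad \gamma(\theta)=\frac{\sin2\theta}{\cos\alpha\,\sin m\theta},\qquad
\Pi(\gamma,\beta)=2\gamma^2-k(k-5)\gamma\beta+k(k+1)\beta^2 .
\end{align*}
The function $\gamma$ is even. Since $t\cot t$ is decreasing, $\gamma$ increases strictly on $[0,\alpha/2]$, from $2/(m\cos\alpha)$ to $T$.

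\begin{lem}\label{lem:curv}
Let $W=2Q+\frac\beta mH$, with $\beta\ge0$. If $2<m\le4$, then $\cR[W]\ge\frac2m\gamma^3+k\beta^3$. If $m\ge4$, then
\begin{align}\label{eq:curv}
\cR[W]\ge\tfrac1m(\gamma+\beta)\,\Pi(\gamma,\beta),
\end{align}
with equality exactly at $\theta=\pm\alpha/2$.
\end{lem}
\begin{proof}{Lemma \ref{lem:curv}}
By symmetry we can take $0\le\theta\le\alpha/2$. With $z=x+iy$, we have
\begin{align*}
W=\operatorname{Re}\Phi(z)-\tfrac12|z|^2,\qquad \Phi(z)=\frac{z^2}{2\cos\alpha}+\frac{\beta z^m}{m}.
\end{align*}
Let $g=W_x-iW_y=\Phi'(z)-\bar z$. Evaluating the Hessian of $W$ on the vector $i\bar g$ gives
\begin{align*}
\cK[W]=|g|^2+\operatorname{Re}(\Phi''\bar g^2).
\end{align*}
On $|z|=1$, put $\psi=m\theta$ and
\begin{align*}
A=\frac{e^{2i\theta}}{\cos\alpha}-1=\xi+i\eta .
\end{align*}
Then $\xi,\eta\ge0$, $\ \xi^2+\eta^2+2\xi=T^2$ and $\eta=\gamma\sin\psi$. Also, $zg=A+\beta e^{i\psi}$ and $z^2\Phi''=1+A+k\beta e^{i\psi}$. Hence
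\begin{align*}
\cK[W]=2(\xi+\beta\cos\psi)^2+\operatorname{Re}\Big[(A+k\beta e^{i\psi})(\bar A+\beta e^{-i\psi})^2\Big]=K_0+K_1\beta+K_2\beta^2+K_3\beta^3,
\end{align*}
where
\begin{align*}
K_0&=T^2\xi, & K_1&=\big(2T^2+k\xi^2-k\eta^2\big)\cos\psi+2k\xi\eta\sin\psi,\\
K_3&=k\cos\psi, & K_2&=2\cos^2\psi+2\eta\sin\psi\cos\psi+\big(2k-1+2\cos^2\psi\big)\xi .
\end{align*}
Since $\xi'=-2\eta$, $\xi(\alpha/2)=0$, and $\gamma$ is increasing,
\begin{align}\label{eq:xi}
\xi(\theta)=\int_\theta^{\alpha/2}2\gamma(t)\sin mt\,dt\ \ge\ \tfrac2m\gamma(\theta)\cos\psi .
\end{align}
For $\theta<\alpha/2$ we have $\gamma<T$, and so
\begin{align*}
\frac{K_0}{\cos\psi}>\frac2m\gamma^3,\qquad
\frac{K_1}{\cos\psi}\ge2T^2-k\Big(1-\frac4m\Big)\eta^2,\qquad
\frac{K_2}{\cos\psi}\ge2\cos\psi+2\gamma\sin^2\psi+\frac{2(2k-1)}m\gamma .
\end{align*}
If $m\le4$, then $K_1,K_2\ge0$, and the first claim follows. If $m\ge4$, then $\eta\le\gamma\le T\le1$. In particular $\cos\psi\ge\gamma\cos^2\psi$, and we obtain
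\begin{align*}
\frac{K_1}{\cos\psi}\ge\frac{2+5k-k^2}{m}\gamma^2,\qquad \frac{K_2}{\cos\psi}\ge\frac{6k}m\gamma .
\end{align*}
This gives \eqref{eq:curv}, with strict inequality for $\theta<\alpha/2$, because
\begin{align*}
(\gamma+\beta)\Pi(\gamma,\beta)=2\gamma^3+(2+5k-k^2)\gamma^2\beta+6k\gamma\beta^2+km\beta^3 .
\end{align*}
As $\theta\to\alpha/2$, we have $\psi\to\pi/2$, $\eta\to T$, $\gamma\to T$, and $\xi/\cos\psi\to2T/m$. Each of the bounds becomes an equality in this limit.
\end{proof}

Every dilate of $Q+\Lambda H$, $\Lambda\ge0$, is a positive multiple of one of the functions
\begin{align*}
U_\tau=(1-\tau)Q+\tau H,\qquad0\le\tau\le1 .
\end{align*}

\begin{cor}\label{cor:sign}
Consider $\cR[U_\tau](\theta)$ as a function on $[0,1]\times[-\alpha/2,\alpha/2]$.
\begin{enumerate}
\item[(a)] If $2<m<9$, it is strictly positive.
\item[(b)] If $m=9$, it is nonnegative. It vanishes only when $\theta=\pm\alpha/2$ and the inward normal derivative of $U_\tau$ on the sides is a positive multiple of $r+\frac16r^8$.
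\item[(c)] If $m>9$, it is negative at some point with $0<\tau<1$ and $|\theta|<\alpha/2$.
\end{enumerate}
\end{cor}
\begin{proof}{Corollary \ref{cor:sign}}
The value $\tau=1$ is covered by \eqref{eq:RH}, and for $\tau<1$ the function $U_\tau$ is a positive multiple of some $W$ in Lemma \ref{lem:curv}. The discriminant of $\Pi$ is
\begin{align*}
k^2(k-5)^2-8k(k+1)=k(k-1)^2(k-8).
\end{align*}
So $\Pi$ is positive definite for $1<k<8$, which gives (a). For $k=8$ we have $\Pi=2(\gamma-6\beta)^2$. The inward normal derivative of $W$ is $Tr+\beta r^k$, and (b) follows. For $k>8$, there is $\beta>0$ with $\Pi(T,\beta)<0$. The equality case of \eqref{eq:curv} and continuity in $\theta$ then give (c).
\end{proof}

\begin{proof}{Proposition \ref{prop:model}}
As $\ell$ ranges over $(0,\infty)$, the dilate $(Q+H)(\ell\,\cdot)$ ranges over positive multiples of all the $U_\tau$ with $0<\tau<1$. By Corollary \ref{cor:sign}, $\cK[Q+H]$ is positive throughout $\Sigma$ if $m\le9$, and is negative somewhere in $\Sigma$ if $m>9$.
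\end{proof}

\section{The level sets of $u_\la$ for $\la$ near the first eigenvalue}\label{sec:angle}

We now prove Theorem \ref{thm:angle}. Normalise $\phi$ so that $\int_\Om\phi=\int_\Om\phi^2$. Expanding in eigenfunctions shows that $(\la_1-\la)u_\la\to\phi$ in $L^2(\Om)$ as $\la\uparrow\la_1$. By interior and boundary estimates,
\begin{align}\label{eq:conv}
(\la_1-\la)u_\la\to\phi\quad\text{in }C^3\text{ on compact subsets of }\overline\Om\text{ containing no vertex.}
\end{align}
In particular $u_\la\to\infty$ pointwise in $\Om$, and part (i) follows from Lemma \ref{lem:large}. For part (ii), we first work in a neighbourhood of each vertex whose size is independent of $\la$.

\begin{lem}\label{lem:vertex}
Suppose that $\Om$ agrees with $\Sigma$ near the origin, and that $\pi/9\le\alpha<\pi$. There are $\ell_0>0$ and $\la_0<\la_1$ such that $\cK[u_\la]>0$ in $\Sigma_{\ell_0}$ for all $\la\in(\la_0,\la_1)$.
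\end{lem}
\begin{proof}{Lemma \ref{lem:vertex}}
Fix $R_0\le1$ such that $\la_1R_0^2\le1$ and $\Om\cap\{r<2R_0\}=\Sigma_{2R_0}$. It is enough to show that, for each $\ell<\ell_0$, some positive multiple $\tilde u$ of $u_\la(\ell\,\cdot)$ has $\cR[\tilde u]>0$. Let $\mathcal A=\Sigma\cap\{\frac12<r<2\}$. For functions $\zeta$ vanishing on the sides, and $0\le\mu\le1$, Schauder estimates give
\begin{align}\label{eq:schauder}
\|\zeta\|_X\le C\big(\|\zeta\|_{L^\infty(\mathcal A)}+\|\Delta\zeta+\mu\zeta\|_{C^2(\overline{\mathcal A})}\big).
\end{align}
All constants in this proof are independent of $\ell$ and $\la$.

\emph{Case 1: $2<m<9$.} Given $\eps>0$, let $\rho$ and $\Lambda=\Lambda(\la)$ be as in Theorem \ref{thm:approx}, with $L=\la_1$. For $\ell<\rho/2$, set
\begin{align}\label{eq:norm}
\tilde u=\frac{u_\la(\ell\,\cdot)}{\ell^2+\Lambda\ell^m},\qquad\tau=\frac{\Lambda\ell^m}{\ell^2+\Lambda\ell^m}.
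\end{align}
Then $|\tilde u-U_\tau|\le C\eps$ in $\mathcal A$, and $(\Delta+\la\ell^2)(\tilde u-U_\tau)=-\la\ell^2U_\tau$. By \eqref{eq:schauder},
\begin{align*}
\|\tilde u-U_\tau\|_X\le C(\eps+\ell^2).
\end{align*}
By Corollary \ref{cor:sign}(a) and compactness, $\cR[U_\tau]$ has a positive lower bound. Hence $\cR[\tilde u]>0$ once $\eps$, and then $\ell_0$, are small.

\emph{Case 2: $m=9$.} Let $Q_4=r^4q(\theta)$, where $q''+16q=-Q|_{r=1}$ and $q(\pm\alpha/2)=0$. Then $\Delta Q_4=-Q$. The first Dirichlet eigenvalue of the interval is $81>16$, so $q$ exists and is nonnegative.

Write $u_\la=v+w$ as in Lemma \ref{lem:split}, with $R=R_0$ and $V=L=\la$. Then $w$ is the function $w_\la$ of \eqref{eq:series}. By \eqref{eq:coef}, for a suitable $\Lambda\ge0$,
\begin{align*}
w=\Lambda H\big(1-\tfrac1{40}\la r^2+O(r^4)\big)\qquad\text{in }\Sigma_{R_0/2}.
\end{align*}
The function $v-Q-\la Q_4$ is uniformly bounded, vanishes on the sides, and satisfies
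\begin{align*}
(-\Delta-\la)(v-Q-\la Q_4)=\la^2Q_4=O(r^4).
\end{align*}
In $\Sigma_{R_0}$ we have $\cos8\theta\ge\cos(4\pi/9)>0$ and $(-\Delta-\la)(r^6\cos8\theta)\ge27r^4\cos8\theta$. Comparison with multiples of $r^6\cos8\theta$ therefore gives $v=Q+\la Q_4+O(r^6)$.

Define $\tilde u$ and $\tau$ by \eqref{eq:norm}, and let
\begin{align*}
\widehat U_\tau=(1-\tau)Q_4-\tfrac{\tau}{40}r^2H,\qquad\zeta=\tilde u-U_\tau-\la\ell^2\widehat U_\tau .
\end{align*}
We have shown that $\zeta=O(\ell^4)$ in $\mathcal A$. Since $\Delta\widehat U_\tau=-U_\tau$, we also have $(\Delta+\la\ell^2)\zeta=-\la^2\ell^4\widehat U_\tau$. So $\|\zeta\|_X=O(\ell^4)$ by \eqref{eq:schauder}, and
\begin{align}\label{eq:expand}
\cR[\tilde u]=\cR[U_\tau]+\la\ell^2\cR_1(\tau,\theta)+O(\ell^4).
\end{align}
Here the continuous function $\cR_1$ is the derivative of $\cR$ at $U_\tau$ in the direction $\widehat U_\tau$.

We claim that $\cR_1>0$ wherever $\cR[U_\tau]=0$. By Corollary \ref{cor:sign}(b), such a point lies on a side, and the normal derivative of $U_\tau$ is a positive multiple of $\omega=r+\frac16r^8$. By \eqref{eq:side}, the sign of $\cR_1$ there is that of the first variation of $2\omega'^2-\omega\omega''$ at $r=1$. At $r=1$ we have $(\omega,\omega',\omega'')=(\frac76,\frac73,\frac{28}3)$, so the variation in the direction $r^j$ equals
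\begin{align*}
\tfrac{28}3j-\tfrac76j(j-1)-\tfrac{28}3=\tfrac76(j-1)(8-j).
\end{align*}
This is positive for $j=3$ and negative for $j=10$. The inward normal derivative of $\widehat U_\tau$ is $c_1r^3-c_2r^{10}$, with $c_1\ge0$ and $c_2>0$, and the claim follows.

Thus $\cR_1$ has a positive lower bound on a neighbourhood of the zero set of $\cR[U_\tau]\ge0$, and $\cR[U_\tau]$ has a positive lower bound off this neighbourhood. By \eqref{eq:expand}, $\cR[\tilde u]>0$ for $\la_1/2\le\la<\la_1$ and all small $\ell$.

\emph{Case 3: $1<m\le2$.} By \eqref{eq:conv} and Hopf's lemma, $(\la_1-\la)u_\la\ge cH$ on the arc $r=R_0$ when $\la$ is near $\la_1$. As $u_\la$ is superharmonic, this also holds in $\Sigma_{R_0}$. Since $m\le2$,
\begin{align}\label{eq:lower}
u_\la(\ell,0)\ge c\,(\la_1-\la)^{-1}\ell^2\qquad\text{for }0<\ell\le R_0 .
\end{align}
Given $\eps>0$, we apply Lemma \ref{lem:split} with $L=\la_1$ and $R=N\ell$. Choose $N\ge4$ large, and then $\ell_0\le R_0/N$ small, so that $|w-\Lambda H|\le\eps\Lambda H$ in $\Sigma_{2\ell}$ whenever $\ell<\ell_0$. By \eqref{eq:lower}, we can then choose $\la_0$ so that
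\begin{align*}
0\le v\le N^2\ell^2/3\le\eps\,u_\la(\ell,0)\qquad\text{for }\la>\la_0 .
\end{align*}
It follows that $\tilde u=u_\la(\ell\,\cdot)/u_\la(\ell,0)$ satisfies $\tilde u=H+O(\eps)$ in $\mathcal A$. Moreover,
\begin{align*}
(\Delta+\la\ell^2)(\tilde u-H)=-\la\ell^2H-\ell^2/u_\la(\ell,0).
\end{align*}
So $\|\tilde u-H\|_X\le C(\eps+\ell^2)$ by \eqref{eq:schauder}. By \eqref{eq:RH}, $\cR[\tilde u]>0$ when $\eps$ and $\ell_0$ are small.
\end{proof}

Away from the vertices we use the following strict form of log-concavity.

\begin{prop}[Andrews and Clutterbuck \cite{AC}]\label{prop:AC}
On a bounded convex domain of diameter $d$, the first Dirichlet eigenfunction satisfies $D^2\log\phi\le-\pi^2d^{-2}I$.
\end{prop}

This is the infinitesimal form of the modulus of concavity for $\log\phi$ proved in \cite{AC} on smooth strictly convex domains. It passes to all bounded convex domains by exhaustion, because the concavity of $\log\phi+\frac12\pi^2d^{-2}|\cdot|^2$ is preserved under pointwise limits.

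\begin{proof}{Theorem \ref{thm:angle}(ii)}
We check \eqref{eq:crit} for $u_\la$ at every point of $\Om$. By Lemma \ref{lem:vertex}, there is $\ell_0>0$ such that it holds within distance $\ell_0$ of every vertex, for all $\la$ near $\la_1$. Let $\Om'$ be the rest of $\Om$, and let $\varrho$ denote the distance to $\pa\Om$.

Proposition \ref{prop:AC} gives $\cK[\phi]\ge\pi^2d^{-2}\phi|\nabla\phi|^2$. By Hopf's lemma, there are $c>0$ and $\delta\in(0,\ell_0/2)$ such that $\cK[\phi]\ge c\varrho$ in $\Om'\cap\{\varrho<\delta\}$. Both $\cK[\phi]$ and $\cK[(\la_1-\la)u_\la]$ vanish on the sides. Integrating their difference from the nearest boundary point and using \eqref{eq:conv}, we see that it is $o(1)\varrho$ on this set as $\la\uparrow\la_1$. So $\cK[u_\la]>0$ there for $\la$ near $\la_1$.

Finally, on the compact set $\{\varrho\ge\delta\}$, \eqref{eq:conv} and Proposition \ref{prop:AC} show that $D^2\log u_\la$ is negative definite for $\la$ near $\la_1$. This also implies \eqref{eq:crit}. Hence $u_\la$ is quasiconcave.
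\end{proof}

\end{document}
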